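\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{An inverse nodal theorem for Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35R30, 58J50; Secondary 35P20, 32U05}
\keywords{Inverse nodal problem, anisotropic metric, quadratic first integral, geometric optics, plurisubharmonic function}

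\begin{abstract}
We study the recovery of a Riemannian metric from the nodal sets of eigenfunctions, when neither the eigenvalues nor the conformal class are known. Consider two Schr\"odinger operators on a closed manifold, or on an arbitrary domain with Dirichlet conditions. We prove that if they share the nodal sets of a density one part of an eigenbasis, then each metric is a first integral of the geodesic flow of the other. Nodal sets therefore determine, up to a constant factor, a generic metric, every negatively curved metric on a closed manifold, and every metric on a closed surface of negative Euler characteristic. We also characterize the closed surfaces, the closed Einstein manifolds and the smooth plane domains for which uniqueness fails. The main new tool is a Liouville type theorem for solutions of two different Helmholtz equations which have the same sign.
\end{abstract}

\maketitle

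\section{Introduction and main results}

\subsection{Statement of the problem}
Let $M$ be a smooth closed manifold of dimension $n\ge2$ and let $\Omega\subset M$ be open, connected and nonempty. We allow $\Omega=M$ and impose no regularity on $\p\Omega$. This covers bounded Euclidean domains and interiors of compact manifolds with boundary.

For $\ell=1,2$, let $g_\ell$ be a smooth metric on $M$, with volume $dv_\ell$, and let $q_\ell\in C^\infty(M;\R)$. We denote by
\[
H_\ell=-\Delta_{g_\ell}+q_\ell
\]
the self-adjoint operator in $L^2(\Omega,dv_\ell)$ with form domain $H^1_0(\Omega)$. Its principal symbol is $p_\ell(x,\xi)=\sum g_\ell^{jk}(x)\xi_j\xi_k$. The nodal set of a real eigenfunction $\phi$ is $Z(\phi)=\{x\in\Omega:\phi(x)=0\}$. We consider the following condition.
\begin{itemize}
\item[(N)] There are a real orthonormal eigenbasis $(\phi_k)$ of $H_1$, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$, a set $S\subset\mathbb N$ of density one, and linearly independent real eigenfunctions $\psi_k$, $k\in S$, of $H_2$, such that
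\[
Z(\phi_k)=Z(\psi_k),\qquad k\in S.
\]
\end{itemize}
We write $\mu_k$ for the eigenvalue of $\psi_k$. Nothing is assumed about these numbers, not even that they increase with $k$. The anisotropic inverse nodal problem asks what (N) implies about $g_1$ and $g_2$. It is already of interest when $q_1=q_2=0$.

\subsection{Obstruction to uniqueness}
Multiplying an operator by a positive constant does not change its eigenfunctions, so the metric can be found at best up to scale.

Commuting operators give a second obstruction. On a rectangle, the operators $-a\p_1^2-b\p_2^2$, $a,b>0$, have a common eigenbasis. On a disc, so do $-\Delta$ and $-\Delta-\p_\theta^2$. The principal symbols of commuting operators have zero Poisson bracket. We call a smooth function $p$ on $T^*\Omega$ a \emph{quadratic integral} of $g_1$ if it is a quadratic form on each fibre and $\{p_1,p\}=0$. It is \emph{trivial} if it is a constant multiple of $p_1$.

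\subsection{Known results}
McLaughlin \cite{Mc} showed that the nodes of the eigenfunctions of a Sturm--Liouville operator determine the potential up to a constant. Hald and McLaughlin \cite{HM1} treated other coefficients in dimension one. In the memoir \cite{HM2} they recovered a sufficiently smooth potential on almost every rectangle, and Lee and McLaughlin \cite{LMc} studied the density of a rectangular membrane. These two works rest on perturbation theory around separated eigenfunctions. Radial potentials in a ball are considered in \cite{CHWX}, by reduction to dimension one. A related problem uses only the numbers of nodal domains; see \cite{GKS,Kl} for results within special separable families.

There is also a local theory of solutions with a common zero set. Brelot and Choquet \cite{BC} observed that a nonzero harmonic polynomial has no nonconstant nonnegative factor, and Murdoch \cite{Mu} proved a division theorem for harmonic polynomials. Bourgain and Rudnick \cite{BR} studied common zeros of toral eigenfunctions by complexification. Logunov and Malinnikova \cite{LM} proved Harnack inequalities for ratios of harmonic functions with the same zeros. Lin and Lin \cite{LL} allowed two different elliptic operators and compared the growth of the two solutions.

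For boundary spectral data, Isozaki \cite{I} found that only high frequencies matter. Bellassoued, Choulli, Dos Santos Ferreira, Kian and Stefanov \cite{BCDKS} carried this idea to simple manifolds. They expand solutions built by geometric optics in the eigenbasis, show that the discrepancy between two sets of data disappears at high frequency, and obtain in the limit an identity along geodesics. We use their scheme in Section 5.

\subsection{Preliminaries}
We write $D=-i\p$, and $B_r$ for the ball of radius $r$ about the origin of $\R^n$. The dot product is extended bilinearly to $\C^n$. The support function of a compact convex set $K\subset\R^n$ is $\sigma_K(y)=\max_{\xi\in K}\xi\cdot y$. We call $K$ symmetric if $K=-K$. An entire function is \emph{real} if it is real on $\R^n$. We use without further comment that a closed set of Hausdorff dimension at most $n-2$ does not disconnect a connected $n$-manifold.

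\subsection{Main results}
Our first result says that uniqueness up to scale can fail only in the presence of a nontrivial quadratic integral.

\begin{theorem}\label{t1}
If \textup{(N)} holds, then $\{p_1,p_2\}=0$ on $T^*\Omega$. Moreover, $g_1$ and $g_2$ have the same normal line at every point of $\p\Omega$ near which $\Omega$ is a smooth half-space.
\end{theorem}

\begin{definition}
The operator $H_1$ is \emph{nodally rigid} if, for every $H_2$ such that \textup{(N)} holds, $g_2$ is a constant multiple of $g_1$ in $\Omega$.
\end{definition}

No assumption is made on $g_2$ in this definition.

\begin{theorem}\label{t2}
For every $q_1$, the operator $H_1$ is nodally rigid in each of the following cases.
\begin{enumerate}
\item[(i)] $\Omega=M$ and the geodesic flow of $g_1$ has a dense orbit in the unit cosphere bundle, as happens in negative curvature.
\item[(ii)] $\Omega=M$ is a surface of negative Euler characteristic.
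\item[(iii)] $\Omega$ is any given domain and $g_1$ is a generic smooth metric.
\end{enumerate}
\end{theorem}

In two settings we obtain a necessary and sufficient condition.

\begin{theorem}\label{t3}
\textup{(a)} Let $(M,g_1)$ be a closed connected surface or Einstein manifold. Then $-\Delta_{g_1}$ is nodally rigid if and only if every quadratic integral of $g_1$ is trivial.

\textup{(b)} The Dirichlet Laplacian of a smooth bounded plane domain fails to be nodally rigid if and only if the boundary is an ellipse or a pair of confocal ellipses. Circles and concentric circles are included.
\end{theorem}

The competitor $H_2$ constructed in Theorem \ref{t3} has in general a nonconstant potential. When $g_1$ has nontrivial quadratic integrals we do not classify all the operators satisfying (N).

To our knowledge, these are the first results which recover a general metric tensor from nodal sets. The natural first attempt is to compare Rayleigh quotients on nodal domains. This bounds from below the \emph{average} of $p_2$ over the frequencies present in $\phi_k$, which is too little when $p_2/p_1$ depends on the direction. The next theorem gives the bound at \emph{every} frequency.

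\begin{theorem}\label{t4}
Let $p_1,p_2$ be positive definite quadratic forms on $\R^n$. Let $U,V$ be nonzero real solutions of
\[
p_1(D)U=U,\qquad p_2(D)V=V\qquad\text{in }\R^n,
\]
with $UV\ge0$. If $U$ is a tempered distribution, then $p_2\ge1$ on $\supp\widehat U$.
\end{theorem}

No growth condition is imposed on $V$. This matters because $\psi_k$ might be exponentially small where $\phi_k$ lives. The pair $U=\sin x_1$, $V=e^{x_2}\sin x_1$, with $p_2=2\xi_1^2+\xi_2^2$, shows that the inequality can be strict. The proof is a transcendental version of the argument of Brelot and Choquet.

\subsection{Outline}
Section 2 collects facts on plurisubharmonic functions. Theorem \ref{t4} is proved in Section 3. In Section 4 we combine it with Weyl's law to show that functions of $H_2$ are asymptotically diagonal in the basis $(\phi_k)$. In Section 5 we test this property on geometric optics solutions and prove Theorems \ref{t1}, \ref{t2} and \ref{t3}. The appendix recalls two spectral facts valid on arbitrary domains.

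\section{A short review on plurisubharmonic functions}

Plurisubharmonic (psh) functions are not identically $-\infty$, and their limits are taken in $L^1_{\rm loc}$. Two psh functions which agree almost everywhere agree everywhere. We need four known facts.

\smallskip
\noindent(P1) \emph{Compactness and Hartogs' lemma} \cite[Theorem 4.1.9]{H1}. On a connected open set, a sequence of psh functions has a convergent subsequence if it is bounded in $L^1_{\rm loc}$, or if it is locally uniformly bounded above and bounded below at one point. If $w_j\to w$, then $\limsup\sup_X(w_j-\varphi)\le\sup_X(w-\varphi)$ for $X$ compact and $\varphi$ continuous. In particular, $\limsup w_j(z_j)\le w(z)$ when $z_j\to z$.

\smallskip
\noindent(P2) \emph{Two constants estimate.} Let $x_0\in\R^n$ and $\alpha\le\beta$. If $w$ is psh and $w\le\beta$ on $\{|z-x_0|<3r\}$, and $w\le\alpha$ at the real points of this ball, then
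\[
w(z)\le\alpha+C(\beta-\alpha)|\im z|/r,\qquad |z-x_0|<r.
\]
This is the harmonic measure estimate in a half-disc of the line $\zeta\mapsto\re z+\zeta\im z/|\im z|$.

\smallskip
\noindent(P3) \emph{Limits at infinity} (\cite[Chapter XVI]{H1}, \cite{HS}). Let $w$ be psh in $\C^n$, with $w(z)\le C\log(2+|z|)+C|\im z|$. The family $w(t\,\cdot)/t$, $t\ge1$, is relatively compact. There is a nonempty compact convex set $K$ such that every limit $w^*$ as $t\to\infty$ satisfies
\begin{equation}\label{2.1}
w^*(z)\le\sigma_K(\im z),\quad\text{with equality if }z=\zeta x,\ \zeta\in\C,\ x\in\R^n.
\end{equation}
If $w=\log|\widehat\nu|$ for a compactly supported distribution $\nu$, then $K$ is the convex hull of $\supp\nu$.

\smallskip
\noindent(P4) \emph{Normalization.} If $f_j$ are psh in $\{|z|<2\}$ and the measures $\Delta f_j$ have bounded mass, there are holomorphic polynomials $\Pi_j$ such that $f_j-\re\Pi_j$ is bounded in $L^1(\{|z|<1\})$. If $f_j(\bar z)=f_j(z)$, they can be taken real, by averaging.

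Indeed, the mass of the positive current $dd^cf_j$ is controlled by that of $\Delta f_j$. A closed real $(1,1)$-current of finite mass on a ball has an $L^1_{\rm loc}$ potential, unique modulo pluriharmonic functions. By the closed graph theorem the resulting map into $L^1(\{|z|<3/2\})$ modulo pluriharmonic functions is bounded. One then replaces the pluriharmonic corrections by Taylor polynomials.

\smallskip
Let $R_j\to\infty$ and let $W_j$ be real entire functions. If $R_j^{-1}\log|W_j|$ converges to a psh function $w$ on a ball with real centre or on $\C^n$, we call $w$ the \emph{profile} of $(W_j)$ at the scales $R_j$. It satisfies $w(\bar z)=w(z)$.

\begin{lemma}\label{L.2.1}
Let $w$ be the profile of $(W_j)$ near $x_0\in\R^n$. For every real neighborhood $I$ of $x_0$,
\[
\liminf_{j\to\infty}R_j^{-1}\log\int_I|W_j|\,dx\ge w(x_0).
\]
\end{lemma}

\begin{proof}
Suppose that $\int_I|W_j|\le e^{\alpha R_j}$ along a subsequence. For small $\delta$, the psh functions $R_j^{-1}\log\int_{B_\delta}|W_j(z+x)|\,dx$ are uniformly bounded above near $x_0$, and are at most $\alpha$ at real points near $x_0$. By (P2) they are at most $\alpha+C|y|$ at $x_0+iy$. For small $r$, the integral of $|W_j|$ over $\{|z-x_0|<r\}$ is therefore $O(e^{(\alpha+Cr)R_j})$. By Jensen's inequality the mean of $w$ on this ball is at most $\alpha+Cr$. Hence $w(x_0)\le\alpha$.
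\end{proof}

For $x_0\in\R^n$, $t>0$ and a real polynomial $\Pi$, the function
\begin{equation}\label{2.2}
t^{-1}\big(w(x_0+tz)-\re\Pi(z)\big)
\end{equation}
is the profile of $e^{-R_j\Pi(z)}W_j(x_0+tz)$ at the scales $tR_j$. A limit of such functions is called a \emph{blow-up} at $x_0$ if $t\to0$, and a \emph{blow-down} if $t\to\infty$ and $x_0=0$. We take $\Pi=0$ unless otherwise stated. By a diagonal argument, these limits are profiles on $\C^n$ of functions of the same form. This can be done for finitely many profiles at once, with common scales.

Let $\PP$ be the class of psh functions on $\C^n$ which vanish on $\R^n$ and are bounded above by a multiple of $|\im z|$. By (P1), an element of $\PP$ has blow-ups and blow-downs along a subsequence of any given sequence of $t$, and they belong to $\PP$.

\begin{lemma}\label{L.2.2}
Let $w$ be a profile. For a dense set of real points $x_1$ in its domain, $w(x_1)$ is finite and there is $a\in\R^n$ such that
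\[
t^{-1}\big(w(x_1+tz)-w(x_1)\big)-a\cdot\re z
\]
has a limit along a sequence $t\to0$ whose blow-downs exist and belong to $\PP$.
\end{lemma}

\begin{proof}
By (P2), $w$ is finite on a dense set of real points. Let $x'$ be one of them, and let $x_1$ maximize $w(x)-T|x-x'|^2$ on a small closed real ball about $x'$. If $T$ is large, $x_1$ is as close to $x'$ as we wish. With $a=2T(x_1-x')$, we have $w(x_1+x)\le w(x_1)+a\cdot x+Tx\cdot x$ for small real $x$. By (P2), for small complex $z$,
\[
w(x_1+z)\le w(x_1)+\re(a\cdot z+Tz\cdot z)+C|\im z|.
\]
The rescaled functions vanish at $0$. By (P1) they have a limit, which is at most $C|\im z|$. Now apply (P3).
\end{proof}

\section{Solutions with the same sign}

\subsection{Division and compactness}

\begin{lemma}\label{L.3.1}
Let $U,V$ be continuous on $\overline B_1$, let $C_0,N\ge1$, and put $m=n(N+1)$. Assume that
\[
|V(x)|\le C_0\rho^{-n}\int_{B(x,\rho)}|V|,\qquad \big|\{|U|<\e\}\big|\le C_0\e^{1/N}
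\]
for all balls $B(x,\rho)\subset B_1$ and all $\e>0$. Then
\[
\sup_{B_1}(1-|x|)^m|V|\le(2eC_0^2)^{N+1}(m+1)^m\int_{B_1}|UV|.
\]
\end{lemma}

\begin{proof}
Let the supremum be attained at $x_0\in B_1$, and set $\rho=(1-|x_0|)/(m+1)$. Then $|V|\le e|V(x_0)|$ on $B(x_0,\rho)$, so
\[
|V(x_0)|\le C_0\rho^{-n}\Big(\e^{-1}\int_{B_1}|UV|+eC_0\e^{1/N}|V(x_0)|\Big).
\]
Take $\e^{1/N}=\rho^n/(2eC_0^2)$ and absorb the last term.
\end{proof}

The next lemma is close to the compactness results of \cite{LM,LL}. We give a direct proof.

\begin{lemma}\label{L.3.2}
Let $L_j$ be second order operators, defined on balls exhausting $\R^n$, whose real coefficients converge in $C^\infty_{\rm loc}$ to those of an elliptic operator with constant coefficients. Let $U_j\to U$ in $C^\infty_{\rm loc}$, with $U\not\equiv0$ real analytic. Assume that $U_j,V_j$ are real and
\[
L_jV_j=0,\qquad U_jV_j\ge0,\qquad\sup_{B_1}|V_j|=1.
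\]
Then a subsequence of $V_j$ converges in $C^\infty_{\rm loc}(\R^n)$ to a nonzero function.
\end{lemma}

\begin{proof}
Fix $r\ge2$ and put $d(x)=r-|x|$. Constants may depend on $r$, but not on large $j$.

At each point of $\overline B_r$ some directional derivative $\p_\theta^iU$, $i\ge0$, is nonzero, so $|\p_\theta^iU_j|$ is bounded below nearby. If $i\ge1$ and $|f^{(i)}|\ge c$ on an interval, then $|\{|f|<\e\}|\le C_i(\e/c)^{1/i}$ there. A finite covering gives $|B_r\cap\{|U_j|<\e\}|\le C\e^{1/N}$ for some integer $N$. Interior elliptic estimates and Lemma \ref{L.3.1} yield an integer $m$ such that
\begin{equation}\label{3.1}
\sup_{B_r}d^m|V_j|\le C\int_{B_r}U_jV_j.
\end{equation}

Near $\p B_r$ the transposed operator satisfies $L_j^t(d^i\Phi)=i(i-1)c_jd^{i-2}\Phi+O(d^{i-1})$, where $c_j$ is smooth and bounded away from zero. We can thus choose successively $\Phi_{j,2},\dots,\Phi_{j,m+2}$, supported near $\p B_r$ and bounded in $C^\infty$, so that $\Phi_j=\sum_id^i\Phi_{j,i}$ satisfies
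\[
|U_j-L_j^t\Phi_j|\le Cd^{m+1}\quad\text{in }B_r.
\]
Since $\Phi_j$ has zero Cauchy data, $\int_{B_r}V_jL_j^t\Phi_j=0$. Hence \eqref{3.1} gives
\[
\sup_{B_r}d^m|V_j|\le C\beta_j,\qquad\beta_j:=\sup_{B_r}d^{m+1}|V_j|.
\]
It follows that $\beta_j$ is attained at a point where $d\ge1/C$.

The solutions $V_j/\beta_j$ are locally bounded in $B_r$, and each of their limits is therefore a nonzero analytic function. No such limit vanishes on $B_1$, so $\beta_j$ is bounded. As $r$ is arbitrary, elliptic estimates finish the proof.
\end{proof}

\subsection{Growth of the second solution}

Let $U,V$ be as in Theorem \ref{t4}. They are analytic. After a translation and multiplication by two constants of the same sign, we may assume that $U(0)=V(0)=1$. Since $\widehat U$ is supported in $\{p_1=1\}$, the function $U$ is entire and $|U(z)|\le Ce^{C|z|}$.

\begin{lemma}\label{L.3.3}
The function $V$ is entire, and there is a sequence $R_j\to\infty$ such that $R_j^{-1}\log|V(R_j\,\cdot)|$ is locally uniformly bounded above in $\C^n$.
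\end{lemma}

\begin{proof}
Choose linear coordinates in which $p_2=|\xi|^2$, and set $L(r)=\log\sup_{B_r}|V|\ge0$. The function $\widetilde V(x,t)=e^tV(x)$ is harmonic in $\R^{n+1}$. By the Cauchy estimates for harmonic functions, $V$ is entire and
\begin{equation}\label{3.2}
\log\sup_{|z|\le r}|V|\le L(Cr)+Cr,\qquad r\ge1.
\end{equation}

We first show that
\begin{equation}\label{3.3}
\log\int_{B_r}UV\le L(s)+Cr^2/s,\qquad1\le s\le r.
\end{equation}
Let $\widetilde B_r$ denote balls of $\R^{n+1}$. By positivity, $\int_{B_r}UV\le\int_{\widetilde B_{2r}}U\widetilde V$. Expand $\widetilde V=\sum Y_m$ in homogeneous harmonic polynomials. Orthogonality on $\widetilde B_s$ gives
\[
\|Y_m\|_{L^2(\widetilde B_{2r})}\le Cr^{(n+1)/2}(2r/s)^me^{s+L(s)}.
\]
On $\widetilde B_{2r}$, the polynomial $Y_m$ is orthogonal to all polynomials of degree less than $m$. On $B_{2r}$, the function $U$ differs from its Taylor polynomial of degree $m-1$ by at most $C(4r/s)^{-m}e^{Cr^2/s}$, by Cauchy's estimates on $\{|z|\le8r^2/s\}$. Summing over $m$ proves \eqref{3.3}.

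Next, Cartan's lower bound \cite[Lecture 11]{Le} implies the following. If $f$ is holomorphic and $|f|\le e^N$ on $\{|\zeta|\le2e\}$, and $f(0)=1$, then $\{|f|<\e\}\cap[-1,1]$ has length at most $C\e^{1/N}$. We apply this on each line through the origin and integrate in polar coordinates. Thus $U(r\,\cdot)$ and $V(r\,\cdot)$ satisfy the assumptions of Lemma \ref{L.3.1} with $N=Cr$ and $C_0=Cr^n$. Together with \eqref{3.3} for $s=1$, this gives $L(r/2)\le Cr^2$ for $r\ge1$.

Put $\Lambda(r)=L(r)+r$, so that $r\le\Lambda(r)\le Cr^2$. We choose the scales as P\'olya peaks: let $R_j$ maximize
\[
\frac{\Lambda(r)}{r^{1/2}\max(1,r/j)^2},\qquad r\ge1.
\]
The maximum is at least $j^{1/2}$, so $R_j\to\infty$. With $N_j=\Lambda(R_j)$,
\begin{equation}\label{3.4}
\Lambda(tR_j)\le\max(t^{1/2},t^{5/2})N_j\qquad\text{if }tR_j\ge1.
\end{equation}
By \eqref{3.2}, the functions $N_j^{-1}\log|V(R_j\,\cdot)|$ are locally uniformly bounded above. It remains to show that $N_j=O(R_j)$.

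Otherwise $N_j/R_j\to\infty$ along a subsequence. By (P1) we may assume that, at the scales $N_j$, the functions $V(R_j\,\cdot)$ have a profile $v$ and the functions $U(R_j\,\cdot)$ have profile $0$. As $L(R_j)/N_j\to1$, Hartogs' lemma gives $v\ge1$ at some point of $\overline B_1$. Lemma \ref{L.2.1} yields
\[
\log\int_{B_{2R_j}}UV\ge(1-o(1))N_j.
\]
But \eqref{3.3} with $s=R_j/4$ and \eqref{3.4} bound the left-hand side by $N_j/2+CR_j$. This is a contradiction.
\end{proof}

\subsection{The common factor and its frequencies}

\begin{lemma}\label{L.3.4}
Let $U,W$ be nonzero real entire functions with $UW\ge0$ on $\R^n$. There is a real entire function $F$ such that $U/F$ and $W/F$ are entire and nonnegative on $\R^n$.
\end{lemma}

\begin{proof}
Every divisor in $\C^n$ is principal. Let the divisor of $F$ be the minimum of those of $U$ and $W$. It is invariant under conjugation, so $\overline{F(\bar z)}=e^{\omega(z)}F(z)$ for an entire function $\omega$, which is purely imaginary on $\R^n$. Replacing $F$ by $e^{\omega/2}F$ makes it real.

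The quotients $G=U/F$ and $G'=W/F$ satisfy $GG'\ge0$ on $\R^n$. Their common zeros form an analytic set of complex dimension at most $n-2$. This set is a countable union of holomorphic graphs over open subsets of coordinate subspaces, so its real points have Hausdorff dimension at most $n-2$. Their complement in $\R^n$ is connected and dense, and $G+G'$ does not vanish there. Changing the sign of $F$ if necessary, we get $G+G'\ge0$, and hence $G,G'\ge0$.
\end{proof}

In the next two lemmas $P$ is a polynomial with complex coefficients, $w$ is the profile on $\C^n$ of $(W_j)$ at the scales $R_j$, and
\[
P(D/R_j)W_j=0.
\]

\begin{lemma}\label{L.3.5}
If $w$ satisfies \eqref{2.1}, then $K$ is the convex hull of $K\cap\{P=0\}$.
\end{lemma}

\begin{proof}
The set $K$ is symmetric because $w(\bar z)=w(z)$. Let $\sigma_K$ be differentiable at $y$, and put $\xi=\nabla\sigma_K(y)$. Then $\xi\in K$ and $\xi\cdot y=\sigma_K(y)$. Such $y$ are dense, so it suffices to prove that $P(\xi)=0$.

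At $z_0=-iy$, \eqref{2.1} gives
\[
w(z)\le w(z_0)+\re\big(i\xi\cdot(z-z_0)\big)+o(|z-z_0|).
\]
Fix $\e\in(0,1)$ and a ball $\{|z-z_0|\le r\}$ on which the last term is at most $\e|z-z_0|/2$. On this ball let $z_j$ maximize
\[
R_j^{-1}\log|W_j(z)|-\re\big(i\xi\cdot(z-z_0)\big)-\e|z-z_0|.
\]
Averaging over small balls about $z_0$ shows that the maximum is at least $w(z_0)-o(1)$. By Hartogs' lemma, $|z_j-z_0|<r/2$ for large $j$. Thus
\[
E_j(z)=e^{-i\xi\cdot z}W_j(z_j+z/R_j)/W_j(z_j)
\]
satisfies $E_j(0)=1$ and $|E_j(z)|\le e^{\e|z|}$ for $|z|\le rR_j/2$. By Cauchy's estimates, each derivative of positive order of $E_j$ is $O(\e)$ at $0$. Since $P(\xi+D)E_j=0$, we get $P(\xi)=O(\e)$.
\end{proof}

\begin{lemma}\label{L.3.6}
Let $f$ be the profile of $(F_j)$ at the same scales. Assume that $w,f\in\PP$, that $W_jF_j\ge0$ on $\R^n$, and that $f(z)\le\sigma_K(\im z)$ for a symmetric compact convex set $K$. Then $P$ has a zero in $K$.
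\end{lemma}

\begin{proof}
Suppose not. Choose $\delta\in(0,1)$ so that $|P|$ is bounded below on the complex $3\delta$-neighborhood of $K$. Let $\chi\in C_c^\infty(B_2;[0,1])$ equal $1$ on $B_1$, and put $\chi_0=\chi(2\,\cdot)$. Dropping the index $j$, set
\[
X=\chi We^{-R|x|^2/2},\qquad Y=\chi Fe^{-R|x|^2/2}.
\]
By Hartogs' lemma and Cauchy's estimates, $W$, $F$, $X$, $Y$ and each of their derivatives are bounded by $e^{o(R)}$ on $B_2$. Lemma \ref{L.2.1}, applied to $WFe^{-Rz\cdot z}$ at the origin, gives
\begin{equation}\label{3.5}
\int XY\,dx\ge e^{-o(R)}.
\end{equation}
We show that $X$ and $Y$ have almost disjoint frequencies. Below, $c>0$ is independent of $j$ and $\xi$.

Let $\dist(\xi,K)\ge\delta$, and choose a unit vector $\theta$ with $\xi\cdot\theta\ge\sigma_K(\theta)+\delta$. In the integral defining $\widehat Y(R\xi)$, move the contour to $x-i\delta\chi_0(x)\theta$. This changes it only where $\chi=1$. On the new contour the integrand is bounded by
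\[
\exp R\big(-\tfrac12\delta^2\chi_0(x)-\tfrac12|x|^2+o(1)\big).
\]
Hence $\widehat Y(R\xi)=O(e^{-cR})$.

Let $\dist(\xi,K)\le\delta$, and define
\[
\Psi(x)=\Big(\frac R{2\pi}\Big)^{n/2}\int_{|\eta|\le\delta}\frac{e^{-iRx\cdot(\xi+\eta)-R\eta\cdot\eta/2}}{P(\xi+\eta)}\,d\eta.
\]
Then $P(-D/R)\Psi=e^{-iRx\cdot\xi-R|x|^2/2}+O(e^{-cR})$. For $1\le|x|\le2$, move the contour to $\eta-i\delta\chi_0(\eta/\delta)x/|x|$. The exponential is then bounded by $\exp R(-\frac12\delta\chi_0(\eta/\delta)-\frac12|\eta|^2)$, so $\Psi=O(e^{-cR})$ for these $x$. Integrating by parts and using the equation for $W$, we find
\[
\widehat X(R\xi)=\int\Psi\,[P(D/R),\chi]W\,dx+O(e^{-cR})=O(e^{-cR}).
\]

The $L^1$ norms of $\widehat X$ and $\widehat Y$ are at most $e^{o(R)}$. Plancherel's formula now gives $\int XY=O(e^{-cR})$, contrary to \eqref{3.5}.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}
Let $K$ be the convex hull of $\supp\widehat U$. It is symmetric and lies in $\{p_1\le1\}$. By Lemma \ref{L.3.3}, (P1) and (P3), along a subsequence, $U(R_j\,\cdot)$ and $V(R_j\,\cdot)$ have profiles $u_0$ and $v_0$ at the scales $R_j$, and $u_0$ satisfies \eqref{2.1}.

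\smallskip
\emph{Step 1: removing the growth of $V$.} Let $x_1$ and $a$ be given by Lemma \ref{L.2.2} for $v_0$. Blow up both profiles at $x_1$, subtracting from $v_0$ the affine function in that lemma, and then blow down. We obtain profiles $u,w\in\PP$ of real entire functions $U_j,W_j$, at new scales still called $R_j$, such that
\begin{equation}\label{3.6}
P_1(D/R_j)U_j=0,\qquad P_2(D/R_j)W_j=0,\qquad U_jW_j\ge0\text{ on }\R^n.
\end{equation}
Here $P_1(\xi)=p_1(\xi)-1$ and $P_2(\xi)=p_2(\xi-ia)-1$.

For real $x$ and $s$, the points $z_t=x+is(x_1+tx)$ satisfy $x_1+tz_t=(1+ist)(x_1+tx)$. By \eqref{2.1},
\[
t^{-1}u_0(x_1+tz_t)=|s|\sigma_K(x_1+tx).
\]
Hartogs' lemma shows that every blow-up of $u_0$ at $x_1$ satisfies
\begin{equation}\label{3.7}
u(z)\le\sigma_K(\im z),\qquad u(x+isx_1)=|s|\sigma_K(x_1)\quad(x\in\R^n,\ s\in\R).
\end{equation}
These properties are invariant under \eqref{2.2} with $\Pi=0$, and pass to limits by Hartogs' lemma. They hold for $u$ and for all its later replacements, as does \eqref{3.6}.

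\smallskip
\emph{Step 2: the profile of the common factor.} Let $F_j$ be given by Lemma \ref{L.3.4} for $U_j,W_j$. Since $0\le\Delta\log|F_j|\le\Delta\log|U_j|$, we can apply (P4) to $R_j^{-1}\log|F_j|$. After multiplying $F_j$ by the exponential of a real polynomial and passing to a subsequence, $(F_j)$ has a profile on the unit ball. Apply Lemma \ref{L.2.2} to this profile, and perform the same blow-up and blow-down on $u$ and $w$, with $\Pi=0$.

Keeping the notation, we now have profiles $u,w,f\in\PP$ of $U_j,W_j,F_j$. The quotients $U_j/F_j$ and $W_j/F_j$ are still entire and nonnegative on $\R^n$. They have profiles $\gamma$ and $\gamma'$, and
\begin{equation}\label{3.8}
u=f+\gamma,\qquad w=f+\gamma'
\end{equation}
everywhere. In particular $\gamma=\gamma'=0$ on $\R^n$. Since $f(0)=0$ and $f\le C|z|$, the mean of $|f|$ on $\{|z|<r\}$ is $O(r)$. The submean inequality gives $\gamma,\gamma'\le C|z|$, and (P2) gives $\gamma,\gamma'\in\PP$.

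Blow down all five profiles once more. By (P3) they now satisfy \eqref{2.1}, with symmetric convex sets $K_u,K_w,K_f,K_\gamma,K_{\gamma'}$. Evaluating \eqref{3.7} and \eqref{3.8} on $i\R^n$, we obtain
\begin{equation}\label{3.9}
K_u=K_f+K_\gamma\subset K,\qquad K_w=K_f+K_{\gamma'},\qquad\sigma_{K_u}(x_1)=\sigma_K(x_1).
\end{equation}

\smallskip
\emph{Step 3: the quotients carry no frequencies.} Put $\kappa=1+p_2(a)\ge1$. The real zeros of $P_2$ lie in $\{p_2=\kappa\}$. By Lemma \ref{L.3.5}, $K_w$ is the convex hull of $K_w\cap\{p_2=\kappa\}$, and so lies in $\{p_2\le\kappa\}$.

Since $W_jF_j\ge0$, Lemma \ref{L.3.6} gives $\eta\in K_f$ with $p_2(\eta)=\kappa$. If $\xi\in K_{\gamma'}$, then $\eta\pm\xi\in K_w$, whence
\[
2\kappa+2p_2(\xi)=p_2(\eta+\xi)+p_2(\eta-\xi)\le2\kappa.
\]
Thus $K_{\gamma'}=\{0\}$. The same argument with $P_1$ gives $K_\gamma=\{0\}$. Therefore $K_u=K_w$, and \eqref{3.9} yields
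\[
\sigma_K(x_1)=\max\{\eta\cdot x_1:\ \eta\in K,\ p_2(\eta)\ge1\}.
\]
This holds for a dense set of $x_1$, hence for all $x_1\in\R^n$.

Finally let $\xi_0\in\supp\widehat U$ and take $x_1=\nabla p_1(\xi_0)$. Since $p_1(\xi_0)=1$ and $K\subset\{p_1\le1\}$, the point $\xi_0$ is the only maximizer of $\eta\cdot x_1$ in $K$. Hence $p_2(\xi_0)\ge1$. \qed

\section{Asymptotic spectral analysis}

Assume (N). Adding constants to the potentials, we arrange that $q_\ell\ge1$. Let $\varrho=(dv_2/dv_1)^{1/2}$ and
\[
A=\varrho H_2\varrho^{-1}.
\]
This operator is self-adjoint in $L^2(\Omega,dv_1)$, where all norms and inner products are now taken. We replace $\psi_k$ by $\varrho\psi_k$, so that $A\psi_k=\mu_k\psi_k$.

The quadratic forms of $A$ and $H_1$ are comparable. The numbers $\mu_k$ and $\lambda_k$ are their first Dirichlet eigenvalues on any common nodal domain. Hence
\begin{equation}\label{4.1}
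C^{-1}\lambda_k\le\mu_k\le C\lambda_k,\qquad k\in S.
\end{equation}

The set where an eigenfunction vanishes together with its gradient has dimension at most $n-2$ \cite{HaS}. Outside the two such sets, $\psi_k/\phi_k$ extends to a continuous function without zeros, and so has constant sign. We may therefore assume that
\begin{equation}\label{4.2}
\phi_k\psi_k\ge0\quad\text{in }\Omega,\qquad k\in S.
\end{equation}

We refer to \cite{Z} for the semiclassical quantization $\mathrm{Op}_h$ and for semiclassical measures.

\begin{lemma}\label{L.4.1}
Let $k_j\in S$ and $h_j\to0$, with $h_j^2\lambda_{k_j}\to\lambda$ and $h_j^2\mu_{k_j}\to\mu$, where $\lambda,\mu\in(0,\infty)$. If $b\in C_c^\infty(T^*\Omega)$ is supported in $\{p_2<\mu\}$, then $\|\mathrm{Op}_{h_j}(b)\phi_{k_j}\|\to0$.
\end{lemma}

\begin{proof}
Otherwise, a subsequence has a semiclassical measure whose support contains a point $(x_0,\xi_0)\in T^*\Omega$ with $p_2(x_0,\xi_0)<\mu$. In a chart, choose a closed ball $O$ about $x_0$ and $\beta\in C_c^\infty(\R^n)$ with $\beta(\xi_0)=1$, such that $p_2<\mu$ on $O\times\supp\beta$. Let $u_j=\chi\phi_{k_j}$, where $\chi$ is a real cutoff in the chart, equal to $1$ near $O$. Then
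\[
\int_O|\beta(h_jD)u_j|^2\,dx\ge c>0.
\]
On the other hand, the positive functions
\[
m_j(x)=\int|u_j(x+h_jy)|^2(1+|y|)^{-n-1}\,dy
\]
have bounded integrals. So there are $x_j\in O$ with $|\beta(h_jD)u_j(x_j)|^2\ge c'm_j(x_j)$. We may assume that $x_j\to x_*$.

The functions $U_j(y)=m_j(x_j)^{-1/2}u_j(x_j+h_jy)$ have norm one in $L^2((1+|y|)^{-n-1}dy)$. A subsequence converges weakly in this space, and in $C^\infty_{\rm loc}$ by elliptic regularity. The limit $U$ is real and tempered, and
\[
p_1(x_*,D)U=\lambda U,\qquad\beta(D)U(0)\ne0.
\]
By \eqref{4.2}, Lemma \ref{L.3.2} applies to suitable positive multiples of $\psi_{k_j}(x_j+h_jy)$. It gives a nonzero solution of $p_2(x_*,D)V=\mu V$ in $\R^n$ with $UV\ge0$. By Theorem \ref{t4}, $p_2(x_*,\cdot)\ge\mu$ on $\supp\widehat U$. Hence $\beta(D)U=0$, a contradiction.
\end{proof}

Counting eigenvalues turns this one-sided localization into a two-sided one. We write $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm.

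\begin{proposition}\label{P.4.2}
For a real function $\theta\in C_c^\infty(0,\infty)$, set
\[
T_h=\sum_{k\in S}\theta(h^2\mu_k)(\,\cdot\,,\phi_k)\phi_k.
\]
Then $\|\theta(h^2A)-T_h\|_{\rm HS}^2=o(h^{-n})$ as $h\to0$.
\end{proposition}

\begin{proof}
For $E>0$ let $P_E=\mathbf 1_{[0,E]}(h^2A)$, and let $N_E$ be its rank. Let $Q_E$ be the orthogonal projection onto the span of the $\phi_k$ with $k$ in
\[
S_E=\{k\in S:h^2\mu_k\le E\}.
\]
Since the $\psi_k$ are linearly independent, the rank of $Q_E$ is at most $N_E$. We claim that, for $0<E_0<E$,
\begin{equation}\label{4.3}
\sum_{k\notin S_E}\|P_{E_0}\phi_k\|^2=o(h^{-n}).
\end{equation}

By the comparison of the two forms and Weyl's law \eqref{A.1},
\[
\sum_kh^2\lambda_k\|P_{E_0}\phi_k\|^2=h^2\|H_1^{1/2}P_{E_0}\|_{\rm HS}^2\le CN_{E_0}\le Ch^{-n}.
\]
Thus the indices with $h^2\lambda_k>\Lambda$ contribute at most $C\Lambda^{-1}h^{-n}$ to \eqref{4.3}. For fixed $\Lambda$ there are $O(h^{-n})$ other indices, and only $o(h^{-n})$ of them lie outside $S$. Given $\e>0$, \eqref{A.1} also provides $\chi\in C_c^\infty(\Omega;[0,1])$ such that, for small $h$,
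\[
\sum_k\|P_{E_0}(1-\chi)\phi_k\|^2=\Tr\big((1-\chi)^2P_{E_0}\big)\le\e h^{-n}.
\]
It therefore suffices to show that $\|P_{E_0}\chi\phi_k\|\to0$ uniformly over $k\in S$ with $h^2\lambda_k\le\Lambda$ and $h^2\mu_k>E$.

Take any sequence of such pairs $(h,k)$ with $h\to0$. By \eqref{4.1}, a subsequence satisfies the assumptions of Lemma \ref{L.4.1}, with $\mu\ge E$. Let $\theta_0\in C_c^\infty(-\infty,E)$ equal $1$ on $[0,E_0]$. By \eqref{A.2} and that lemma,
\[
\|P_{E_0}\chi\phi_k\|\le\|\theta_0(h^2A)\chi\phi_k\|=\|\mathrm{Op}_h(\chi\theta_0(p_2))\phi_k\|+O(h)\to0.
\]
This proves \eqref{4.3}.

It follows that $\Tr(P_EQ_E)\ge\Tr(P_{E_0}Q_E)=N_{E_0}-o(h^{-n})$, and so
\[
\|P_E-Q_E\|_{\rm HS}^2\le2N_E-2\Tr(P_EQ_E)\le2(N_E-N_{E_0})+o(h^{-n}).
\]
Letting $E_0\uparrow E$ and using Weyl's law, we get $h^{n/2}\|P_E-Q_E\|_{\rm HS}\to0$. This quantity is bounded, locally uniformly in $E$. Since
\[
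\theta(h^2A)-T_h=-\int\theta'(E)(P_E-Q_E)\,dE,
\]
the result follows by dominated convergence.
\end{proof}

\section{Proof of the main results}

\subsection{Testing on geometric optics solutions}
As in \cite{BCDKS}, we use an ansatz whose phase solves the eikonal equation, so that $H_1$ minus the energy loses only one power of the frequency on it. Since Proposition \ref{P.4.2} is an averaged statement, we also average over the phase.

Let $x_0$ be a point of $\Omega$, or a boundary point near which $\Omega$ is a smooth half-space. Choose coordinates $(x',x_n)$ centred at $x_0$ in which $g_1=dx_n^2+g'(x,dx')$ and $g'(0)$ is Euclidean. In the boundary case we require that $\Omega=\{x_n>0\}$ locally. For $\eta\in\R^{n-1}$, $|\eta|\le1/2$, let $\varphi_\pm(x,\eta)$ be the smooth solutions near $0$ of
\[
p_1(x,d\varphi_\pm)=1,\qquad\varphi_\pm|_{x_n=0}=x'\cdot\eta,\qquad\pm\p_n\varphi_\pm>0.
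\]
In what follows, $\sum_\pm$ contains both signs in the boundary case and only the sign $+$ in the interior case. The operators $\nabla$, $\dive$ and $\Delta$ refer to $g_1$.

\begin{lemma}\label{L.5.1}
For every real $\alpha\in C^\infty(M)$ supported close enough to $x_0$, and every $|\eta|\le1/2$,
\begin{equation}\label{5.1}
J(\eta):=\sum_\pm\int_\Omega p_2(x,d\varphi_\pm)\dive(\alpha^2\nabla\varphi_\pm)\,dv_1=0.
\end{equation}
\end{lemma}

\begin{proof}
For $s\in[1,2]$ put
\[
f=\sum_\pm\pm\,\alpha e^{is\varphi_\pm/h},\qquad r=h(H_1-s^2h^{-2})f.
\]
In the boundary case $f$ vanishes on $\{x_n=0\}$, so in both cases it belongs to the domain of $H_1$. The eikonal equation gives
\[
r=-is\sum_\pm\pm\,e^{is\varphi_\pm/h}\big(2\langle\nabla\varphi_\pm,\nabla\alpha\rangle+\alpha\Delta\varphi_\pm\big)+O_{L^2}(h).
\]
Choose a real $\theta\in C_c^\infty(0,\infty)$ with $\theta(E)=E$ at all the values of $s^2p_2(x,d\varphi_\pm)$ on $\supp\alpha$. Then
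\[
\theta(h^2A)f=\sum_\pm\pm\,s^2p_2(x,d\varphi_\pm)\alpha e^{is\varphi_\pm/h}+o_{L^2}(1).
\]
For amplitudes compactly supported in $\Omega$ this follows from \eqref{A.2}. It extends to $\alpha$ by approximation in $L^2$, because $\theta(h^2A)$ is uniformly bounded. Since $d\varphi_+\ne d\varphi_-$, the cross terms in the inner product tend to zero, and
\begin{equation}\label{5.2}
\big(\theta(h^2A)f,r\big)\to is^3J(\eta).
\end{equation}

On the other hand, expanding in the eigenbasis,
\begin{equation}\label{5.3}
(T_hf,r)=h\sum_{k\in S}\theta(h^2\mu_k)(\lambda_k-s^2h^{-2})|(f,\phi_k)|^2
\end{equation}
is real, whatever the unknown numbers $\mu_k$ are.

The map $(s,\eta)\mapsto s\,d\varphi_\pm(0,\eta)=s(\eta,\pm\sqrt{1-|\eta|^2})$ has nonzero Jacobian. If $\supp\alpha$ is small, H\"ormander's $L^2$ estimate for nondegenerate oscillatory integrals \cite{H2} gives
\[
\iint|(f,v)|^2\,ds\,d\eta\le Ch^n\|v\|^2,\qquad v\in L^2(\Omega).
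\]
Apply this to $v=(\theta(h^2A)-T_h)\phi_k$ and sum over $k$. By Proposition \ref{P.4.2},
\[
\iint\|(\theta(h^2A)-T_h)f\|^2\,ds\,d\eta\le Ch^n\|\theta(h^2A)-T_h\|_{\rm HS}^2\to0.
\]
As $\|r\|$ is bounded, the imaginary parts of \eqref{5.2} and \eqref{5.3} and Fatou's lemma give $\iint s^6J(\eta)^2\,ds\,d\eta=0$. The function $J$ is continuous, so it vanishes.
\end{proof}

\subsection{End of the proof of the main results}

\begin{proof}[Proof of Theorem \ref{t1}]
Since $\varphi_\pm$ solves the eikonal equation,
\[
\big\langle\nabla\varphi_\pm,\nabla[p_2(x,d\varphi_\pm)]\big\rangle=\tfrac12\{p_1,p_2\}(x,d\varphi_\pm).
\]
If $x_0\in\Omega$, integration by parts in \eqref{5.1} gives $\int\alpha^2\{p_1,p_2\}(x,d\varphi_+)\,dv_1=0$ for all admissible $\alpha$. Hence the cubic form $\{p_1,p_2\}(x_0,\cdot)$ vanishes on an open subset of the unit sphere, and so vanishes identically.

At a boundary point, the same integration by parts now leaves only
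\[
\int_{x_n=0}\alpha^2\,\p_n\varphi_+\big(p_2(x,d\varphi_+)-p_2(x,d\varphi_-)\big)\,dS=0.
\]
Thus $p_2(x_0,\eta,\xi_n)=p_2(x_0,\eta,-\xi_n)$ for $|\eta|\le1/2$ and $\xi_n=\sqrt{1-|\eta|^2}$. This means that $g_2^{jn}(x_0)=0$ for $j<n$, so the normal lines coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Theorem \ref{t1} it is enough to show that every quadratic integral $p$ is trivial. In case (i), $p$ is constant on a dense orbit, hence on $\{p_1=1\}$.

Case (ii) is a classical argument \cite{Ko}. Pass to an oriented cover of degree at most two. In an isothermal coordinate $z$ with dual variable $\zeta$, write $p=\re(a\zeta^2)+bp_1$. The coefficient of $\zeta^3$ in $\{p_1,p\}=0$ gives $\p_{\bar z}a=0$. So $a\,\p_z\otimes\p_z$ is a holomorphic section of a line bundle of negative degree, and $a=0$. Then $\{p_1,b\}=0$, and $b$ is constant.

In case (iii), fix a small ball in $\Omega$. Kruglikov and Matveev \cite{KM} proved that a generic smooth metric has only trivial polynomial integrals over it. Thus $p-cp_1$ vanishes over the ball, for some constant $c$. If a quadratic integral vanishes over an open subset of a geodesically convex ball, it vanishes on an open cone in every fibre over that convex ball, and hence on these fibres. By connectedness, $p=cp_1$ over $\Omega$.
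\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We first describe the competitors. Let $p$ be a nontrivial quadratic integral, smooth up to the boundary. For large $C$, the form $p_2=p+Cp_1$ is the symbol of a metric $g_2$ which is not a constant multiple of $g_1$. Set
\[
A=-\dive_{g_1}(g_2^{-1}d\,\cdot\,),\qquad\varrho=(dv_2/dv_1)^{1/2}.
\]
The operator $\varrho^{-1}A\varrho+\Delta_{g_2}$ is real, of order at most one and symmetric for $dv_2$. It is therefore a smooth function $q_2$. If $A$ and $-\Delta_{g_1}$ have a common real eigenbasis $(\phi_k)$, then (N) holds with $\psi_k=\phi_k/\varrho$.

(a) If all quadratic integrals are trivial, Theorem \ref{t1} gives rigidity. Conversely, Carter \cite{Ca} showed that the operator $A$ associated with a quadratic integral commutes with $\Delta_{g_1}$ whenever the corresponding endomorphism of $TM$ commutes with the Ricci endomorphism. This is the case on surfaces and on Einstein manifolds. Diagonalizing $A$ in each eigenspace of $\Delta_{g_1}$ gives the common eigenbasis.

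(b) We view the domain as a subset of a large flat torus. Put $\omega=x_1\xi_2-x_2\xi_1$. Suppose that the boundary consists of ellipses with foci $(\pm c,0)$, $c\ge0$. Separation of variables in elliptic or polar coordinates gives a real Dirichlet eigenbasis which also diagonalizes $(x_1\p_2-x_2\p_1)^2+c^2\p_1^2$. The construction above applies to $p=\omega^2+c^2\xi_1^2$.

Conversely, suppose that rigidity fails. By Theorem \ref{t1} there is a nontrivial quadratic integral for which the boundary is everywhere tangent to a principal direction. Quadratic integrals of a Euclidean plane domain are quadratic forms in $\xi_1,\xi_2,\omega$. After a rigid motion, subtraction of a multiple of $|\xi|^2$ and multiplication by a constant, ours is one of
\[
\omega^2+c^2\xi_1^2,\qquad\omega\xi_2,\qquad\xi_1^2.
\]
Away from the foci, the principal directions define two orthogonal foliations. Their leaves are, respectively, confocal ellipses and hyperbolas (circles and rays if $c=0$), confocal parabolas, and coordinate lines, together with pieces of the axes.

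Each boundary component has a point off the axes. By continuity of its tangent, it contains the whole leaf which is tangent to it at that point. Among these leaves only the ellipses are bounded. So all the components are confocal ellipses, and there are at most two of them because the domain is connected.
\end{proof}

\appendix
\section{Weyl's formula and interior functional calculus}

The two standard facts below need no regularity of $\p\Omega$. First, for $b\in L^\infty(\Omega)$ and $E>0$,
\begin{equation}\label{A.1}
\lim_{h\to0}h^n\Tr\big(b\,\mathbf 1_{[0,E]}(h^2H_\ell)\big)=(2\pi)^{-n}|B_1|E^{n/2}\int_\Omega b\,dv_\ell.
\end{equation}
Indeed, the Dirichlet heat kernel $k_t$ of $\Omega$ is bounded by that of $M$, so $k_t(x,x)\le Ct^{-n/2}$ for $t\le1$. Also $(4\pi t)^{n/2}k_t(x,x)\to1$ at each $x\in\Omega$. For $b\ge0$, dominated convergence and Karamata's theorem give \eqref{A.1}, and the general case follows by linearity. The trace is unchanged when $H_2$ is replaced by the operator $A$ of Section 4.

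Second, for $\theta\in C_c^\infty(\R)$ and $\chi\in C_c^\infty(\Omega)$,
\begin{equation}\label{A.2}
\theta(h^2A)\chi=\mathrm{Op}_h\big(\chi\,\theta(p_2)\big)+O_{L^2\to L^2}(h).
\end{equation}
To see this, quantize with kernels compactly supported in $\Omega\times\Omega$. For nonreal $z$ in a bounded set, $\mathrm{Op}_h(\chi/(p_2-z))$ maps $L^2$ into the domain of $A$, and
\[
(h^2A-z)\,\mathrm{Op}_h\big(\chi/(p_2-z)\big)=\chi+O(h|\im z|^{-N})
\]
for some $N$. Apply $(h^2A-z)^{-1}$ and use the Helffer--Sj\"ostrand formula, as in \cite[Chapter 14]{Z}.

\end{document}
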